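\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\Cp}{\mathbb C_+}
\newcommand{\PP}{\mathcal P}
\allowdisplaybreaks
\begin{document}
\title[Orthogonal polynomials under local hypotheses]
{Bounds and equiconvergence for orthogonal polynomials under local hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The orthonormal polynomials of any measure on the line with finite moments are
shown to be uniformly bounded inside every interval where the measure has a
positive density with modulus of continuity $O(1/|\log\delta|)$. Nothing is assumed
outside the interval, and this modulus is optimal. For determinate measures,
more local smoothness gives uniform asymptotics and an equiconvergence theorem.
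\end{abstract}
\maketitle

\section{Introduction}

The comparison of orthogonal polynomials with cosines is about a century old.
S.~Bernstein and G.~Szeg\H{o} considered a weight $w$ on $[-1,1]$ such that
$w(\cos\vartheta)|\sin\vartheta|$ is positive and has modulus of continuity
$O(|\log\delta|^{-1-\epsilon})$. In this case the orthonormal polynomials $p_n$ are
uniformly bounded, they are asymptotic to shifted cosines, and expansions of
bounded functions are equiconvergent with cosine series
\cite[Chapters XII and XIII]{Sz}.

V.~A.~Steklov had conjectured that a positive lower bound on the weight would
suffice for boundedness inside the interval. This was disproved by
E.~A.~Rakhmanov \cite{Ra1}, see also \cite{ADT}. M.~U.~Ambroladze \cite{Am} gave
counterexamples with continuous positive weights; on the circle they can have
modulus of continuity $O(|\log\delta|^{-1+\epsilon})$. See also S.~Denisov
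\cite{De}.

Smoothness is therefore needed, and the question is whether smoothness near a
point is enough to control $p_n$ near that point. Local theorems were found by
Ya.~L.~Geronimus \cite{Ge}, G.~Freud \cite{Fr} and V.~M.~Badkov \cite{Ba}. The
last of these needs only a Dini condition on a subinterval, but all of them keep
the global Szeg\H{o} condition
\begin{equation}\label{szego}
\int_{-1}^1\frac{\log w(t)}{\sqrt{1-t^2}}\,dt>-\infty .
\end{equation}
Without \eqref{szego}, there are asymptotics in the mean when $w>0$ a.e.\
\cite{MNT}, and pointwise results for weights whose behaviour is prescribed on the
whole support, such as exponential weights \cite{LL1}. The Christoffel--Darboux
kernel at the scale of the zero spacing is known to depend only on local data
\cite{Lu,ELS}, but this does not bound a single $p_n$. For regular measures,
E.~Levin and D.~S.~Lubinsky \cite{LL2} related local boundedness to the
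separation between the zeros of $p_n$ and $p_{n-1}$. As far as we know, local
boundedness itself has remained open even for a regular measure on $[-1,1]$
whose weight is positive and analytic on the subinterval.

Here we show that no global hypothesis is needed. Let $\mu$ be \emph{any}
probability measure on $\R$ with finite moments which, on an interval $I$, has a
positive density $w$ with modulus of continuity $\omega$. We prove that
\begin{equation}\label{logholder}
\omega(\delta)=O\bigl(1/\log(1/\delta)\bigr)\qquad(\delta\to0)
\end{equation}
implies
\[
\sup_{n\ge0}\ \sup_{x\in J}|p_n(x)|\le C
\]
for every compact $J$ in the interior of $I$. The constant depends only on $I$,
$J$ and $w|_I$. Outside $I$ the measure may be singular, and its support may be
unbounded or have infinitely many gaps.

The argument has three parts. In \S\ref{abstract} we adapt the scheme used by
G.~Gigante and K.~Jotsaroop \cite{GJ} for perturbed Jacobi operators. A few
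properties of resemblance with the trigonometric system bound the difference of
two kernels, and density turns this bound into equiconvergence. In our setting the
model cannot be fixed in advance, so we use Dirichlet kernels whose phase is a
nonlinear function depending on $n$.

The main work is in \S\ref{continuous}, where we prove the bound above
(Theorem \ref{bounds}). We also obtain uniform asymptotics when $O$ is replaced by
$o$ in \eqref{logholder} (Theorem \ref{asymptotics}), and a bound under a Dini
condition at a single point (Theorem \ref{point}). There is no differential equation
to start from, and we estimate instead the oscillation of the Weyl functions
attached to the tails of the recurrence. In the Szeg\H{o} class on the circle,
R.~Bessonov and S.~Denisov \cite{BD} did this by means of an entropy, which for our
measures is in general infinite. We replace the entropy by a comparison of the
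solutions coming from the two ends of the recurrence in the hyperbolic metric, an
idea due to S.~V.~Breimesser and D.~B.~Pearson \cite{BP}, see also \cite{Re}.
Theorem \ref{sharp} shows that \eqref{logholder} is exactly the right condition on
$\omega$. It is a variant of the examples in \cite{Am,De}, and we claim no novelty
for it.

In \S\ref{holder} we assume that $w$ is H\"older continuous on $I$ and that the
moment problem is determinate. The criterion of \S\ref{abstract} then applies and
gives equiconvergence (Theorem \ref{equi}). The rest of the measure enters only
through an analytic phase, for which we have an integral formula but no closed
form. This dependence is real: for measures on $[-1,1]$ and H\"older exponent
above $1/2$, equiconvergence with the ordinary cosine series holds if and only if
\eqref{szego} holds (Theorem \ref{cosine}).

\section{An abstract equiconvergence criterion}\label{abstract}

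Throughout, $\mu$ is a probability measure on $\R$ with finite moments and infinite
support, $p_n$ are its orthonormal polynomials, and for $n\ge1$
\[
K_n(x,t)=\sum_{k=0}^{n-1}p_k(x)p_k(t),\qquad S_nf(x)=\int K_n(x,t)f(t)\,d\mu(t).
\]
Intervals denoted by $I$ or $J$, with or without indices, are compact, and
$J\Subset I$ means that $J$ lies in the interior of $I$.

Let $J\Subset I_0$, and let $d\mu=w\,dt$ on $I_0$ with $w$ continuous and positive.
Suppose that there are $c,C>0$, $0<\alpha<1$ and numbers $N_n\to\infty$ such that
the following holds for all large $n$.
\begin{description}
\item[(P1)] There are complex polynomials $E_n$, with $|E_n|\le C$ on $I_0$, such
that
\[
(x-t)K_n(x,t)=\Im\bigl(\overline{E_n(x)}E_n(t)\bigr),\qquad x,t\in\R .
\]
The functions $E_n(t)/(t+i)$ have norm one and tend weakly to zero in $L^2(\mu)$.
\item[(P2)] There are real $\Theta_n\in C^2(I_0)$ with
$cN_n\le\Theta_n'\le CN_n$ and $|\Theta_n''|\le CN_n$.
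\item[(P3)] For $x,t\in I_0$,
\[
|w(t)K_n(x,t)-D_n(x,t)|\le C|x-t|^{\alpha-1},\qquad
D_n(x,t)=\frac{\sin(\Theta_n(x)-\Theta_n(t))}{\pi(x-t)} .
\]
\end{description}
Put $D_nf(x)=\int_{I_0}D_n(x,t)f(t)\,dt$. When $\Theta_n$ is linear this is the
classical Dirichlet integral.

\begin{theorem}\label{criterion}
Assume (P1)--(P3). Let $2\le q<\infty$ and $q>1/\alpha$. Then for every
$f\in L^2(\mu)\cap L^q(I_0)$ we have $S_nf-D_nf\to0$ uniformly on $J$.
\end{theorem}

\subsection{Preliminary results}
We first treat each of the two operators on regular functions.

\begin{lemma}\label{dini}
Assume (P1). Let $f\in L^2(\mu)$ have on $I_0$ a modulus of continuity $\omega_f$
with $\int_0^1\omega_f(r)\,dr/r<\infty$. Then $S_nf\to f$ uniformly on $J$.
\end{lemma}

\begin{proof}
We may take $f$ real. Since $S_n1=1$,
\[
S_nf(x)-f(x)=\Im\Bigl(\overline{E_n(x)}\int\frac{f(t)-f(x)}{x-t}E_n(t)\,d\mu(t)\Bigr).
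\]
For small $r$, the range $|t-x|\le r$ contributes at most
$C\int_0^r\omega_f(u)\,du/u$. The functions
\[
t\mapsto(t+i)\frac{f(t)-f(x)}{x-t}\mathbf 1_{\{|t-x|>r\}}
\]
depend continuously on $x\in J$ in $L^2(\mu)$, so they form a compact set. Their
integrals against $E_n(t)/(t+i)$ therefore tend to zero uniformly. Now let $r\to0$.
\end{proof}

\begin{lemma}\label{jordan}
Assume (P2). If $f$ has bounded variation on $I_0$, then
$D_nf(x)\to\frac12(f(x+)+f(x-))$ for $x\in J$. The convergence is uniform on $J$ if
$f$ is also continuous on $I_0$.
\end{lemma}

\begin{proof}
Let $I_0=[a,b]$, $\phi(t)=\Theta_n(t)-\Theta_n(x)$ and
$k(t)=\phi(t)/((t-x)\phi'(t))$. As $\phi(t)/(t-x)$ is the mean of $\Theta_n'$ between
$x$ and $t$, we have $k(x)=1$ and $|k|+|k'|\le C$. For $t\ge x$ put
\[
Y(t)=\frac1\pi\int_{\phi(t)}^\infty\frac{\sin u}u\,du .
\]
Then $Y(x)=1/2$, $|Y(t)|\le C/(1+N_n(t-x))$ and $D_n(x,t)=-k(t)Y'(t)$. Integrating by
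parts,
\[
\Bigl|\int_x^bD_n(x,t)f(t)\,dt-\frac{f(x+)}2\Bigr|
\le\frac{C\|f\|_\infty}{N_n}+C\int_{(x,b)}\frac{|df|(t)+|f(t)|\,dt}{1+N_n(t-x)} .
\]
This tends to zero, uniformly in $x\in J$ if $|df|$ has no atoms. The interval
$[a,x]$ is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

\begin{proof}
For $x\in J$ and $t\notin I_0$, (P1) gives $|K_n(x,t)|\le C|E_n(t)|/|t+i|$. On $I_0$
we use (P3) and H\"older's inequality, noting that $(1-\alpha)q'<1$. Hence
\[
\sup_J|S_nf-D_nf|\le C\bigl(\|f\|_{L^2(\mu)}+\|f\|_{L^q(I_0)}\bigr).
\]
The functions of $L^2(\mu)$ that are Lipschitz on $I_0$ are dense for the norm on the
right. For them, $S_nf$ and $D_nf$ both tend to $f$ uniformly on $J$, by Lemmas
\ref{dini} and \ref{jordan}.
\end{proof}

\section{Measures with a locally continuous weight}\label{continuous}

We write $z=x+iy$ for a point of the upper half-plane $\Cp$, and
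$\PP_z(t)=y/(\pi|t-z|^2)$ for its Poisson kernel. Let $d$ be the hyperbolic distance
given by $|dz|/y$, and let
\[
\rho(\xi,\zeta)=\frac{|\xi-\zeta|}{|\xi-\bar\zeta|}=\tanh\frac{d(\xi,\zeta)}2 .
\]
Both are metrics on $\Cp$, invariant under its automorphisms. The first formula for
$\rho$ also makes sense for real $\xi$, and then equals $1$. By the Schwarz--Pick
lemma, holomorphic and antiholomorphic self-maps of $\Cp$ do not increase $d$.

We recall some standard identities, see \cite{Ak}. Put
\[
m(z)=\int\frac{d\mu(t)}{t-z},\qquad
\psi_n(z)=\int\frac{p_n(t)}{t-z}\,d\mu(t)=\tilde p_n(z)+m(z)p_n(z),
\]
where $\tilde p_n$ are the (real) polynomials of the second kind. With $a_0=1$,
$p_{-1}=0$ and $\tilde p_{-1}=-1$, both $p_n$ and $\tilde p_n$ solve the recurrence
\[
zu_n=a_{n+1}u_{n+1}+b_{n+1}u_n+a_nu_{n-1},\qquad n\ge0,
\]
where $a_n>0$ and $b_n\in\R$. For any complex $z,\zeta$ and
$u_n=\tilde p_n(z)+\zeta p_n(z)$, induction gives
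\begin{gather}
a_n(p_nu_{n-1}-p_{n-1}u_n)=-1,\label{wronskian}\\
\Im(-a_nu_n\bar u_{n-1})=\Im\zeta-\Im z\sum_{k<n}|u_k|^2.\label{green}
\end{gather}
Define a M\"obius map by $M_n(z)\zeta=-u_n/(a_nu_{n-1})$. By \eqref{green}, it sends
$\Cp$ into itself when $\Im z\le0$, and it is an automorphism of $\Cp$ when $z$ is
real.

For $z\in\Cp$ and $\zeta=m(z)$, the right side of \eqref{green} is positive, by
Bessel's inequality for $1/(t-z)$. Hence the \emph{Weyl functions}
\[
m_n(z)=M_n(z)m(z)=-\frac{\psi_n(z)}{a_n\psi_{n-1}(z)}
\]
are holomorphic self-maps of $\Cp$. They satisfy $m_0=m$ and
\begin{equation}\label{strip}
-1/m_n(z)=z-b_{n+1}+a_{n+1}^2m_{n+1}(z).
\end{equation}

We measure the size of the pair $(p_n,p_{n-1})$ by
\[
Q_n(z,\zeta)=\frac{|p_n(z)+a_n\zeta p_{n-1}(z)|^2}{\Im\zeta},\qquad\zeta\in\Cp .
\]
From \eqref{wronskian} and \eqref{green},
\begin{equation}\label{exact}
\frac1{Q_n(z,m_n(z))}=|\psi_n(z)|^2\Im\frac{-1}{m_n(z)}
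=\Im m(z)-y\sum_{k<n}|\psi_k(z)|^2 .
\end{equation}
For real $x$, the number $1/Q_n(x,\zeta)$ is the imaginary part of the image of
$\zeta$ under an automorphism of $\Cp$. Since $\log\Im\zeta$ is $1$-Lipschitz for $d$,
\begin{equation}\label{lipschitz}
|\log Q_n(x,\zeta)-\log Q_n(x,\zeta')|\le d(\zeta,\zeta').
\end{equation}
So the problem is to control how far $m_n(z)$ travels as $z$ descends to the real
axis.

\subsection{Oscillation of the Weyl functions}

\begin{lemma}\label{two}
Let $U,V:\Cp\to\Cp$, with $U$ holomorphic and $V$ antiholomorphic. Suppose that $V$
extends continuously to $\R$ with values in $\Cp$. Then both
\[
\rho(U(z),V(z))\qquad\text{and}\qquad\frac{y|U'(z)|}{\Im U(z)}
\]
are at most $2\int\rho(U(t),V(t))\PP_z(t)\,dt$.
\end{lemma}

\begin{proof}
Fix $z$, let $\chi(\zeta)=(\zeta-U(z))/(\zeta-\overline{U(z)})$, and put
$h=\chi\circ U-\chi\circ V$. This function is bounded and harmonic, hence the Poisson
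integral of its boundary values. These satisfy $|h|\le2\rho(U,V)$, because
\[
|\chi(\xi)-\chi(\zeta)|=\rho(\xi,\zeta)\,|1-\chi(\xi)\overline{\chi(\zeta)}| .
\]
Now $|h(z)|=\rho(U(z),V(z))$. Since $\chi\circ V$ is antiholomorphic,
$|\partial_zh(z)|=|U'(z)|/(2\Im U(z))$. It remains to note that
$|\partial_z\PP_z(t)|=\PP_z(t)/(2y)$.
\end{proof}

Define
\[
\varepsilon(z)=\int\rho(m(t),m(z))\PP_z(t)\,dt,
\]
and for $n\ge1$
\[
\kappa_n(z)=\sum_{k<n}|p_k(z)|^2,\qquad
r_n(z)=-\frac{p_n(\bar z)}{a_np_{n-1}(\bar z)} .
\]
By the Christoffel--Darboux formula,
\begin{equation}\label{imr}
\Im r_n(z)=\frac{y\kappa_n(z)}{|a_np_{n-1}(z)|^2},
\end{equation}
so $r_n$ is an antiholomorphic self-map of $\Cp$.

\begin{lemma}\label{oscillation}
For every $\mu$ and every $z\in\Cp$,
\begin{align}
\frac{y|m_n'(z)|}{\Im m_n(z)}&\le2\varepsilon(z)&&(n\ge0),\label{osc1}\\
\rho(m_n(z),r_n(z))&\le2\varepsilon(z)+\bigl(4y\kappa_n(z)\Im m(z)\bigr)^{-1/2}
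&&(n\ge1).\label{osc2}
\end{align}
\end{lemma}

\begin{proof}
Fix $z$ and $\zeta=m(z)$. Apply Lemma \ref{two} with $U=m_n$ and
$V(\lambda)=M_n(\bar\lambda)\zeta$. For real $t$ the map $M_n(t)$ preserves $\rho$, so
\[
\rho(U(t),V(t))=\rho(m(t),\zeta)\qquad\text{a.e.}
\]
This gives \eqref{osc1}, and also $\rho(m_n(z),V(z))\le2\varepsilon(z)$.

Let $u_k=\tilde p_k(\bar z)+\zeta p_k(\bar z)$. By \eqref{wronskian} and
\eqref{green},
\[
|V(z)-r_n(z)|=\frac1{|a_nu_{n-1}|\,|a_np_{n-1}(z)|},\qquad
\Im V(z)\ge\frac{\Im\zeta}{|a_nu_{n-1}|^2}.
\]
Combine these with \eqref{imr} and
$\rho(\xi,\xi')^2\le|\xi-\xi'|^2/(4\Im\xi\Im\xi')$. We find
$\rho(V(z),r_n(z))^2\le1/(4y\kappa_n(z)\Im\zeta)$, and \eqref{osc2} follows.
\end{proof}

The integrand in $\varepsilon(z)$ is bounded, so distant parts of the measure have
little effect on it.

\begin{lemma}\label{epsilon}
Write $d\mu=v\,dt+d\sigma$ with $0\le v\in L^2(\R)$ and $\sigma\ge0$. Let
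$\lambda\ge\lambda_0>0$. Then
\[
\varepsilon(z)\le C(\lambda_0)\,\eta(z),\qquad
\eta(z)^2=\int|v-\lambda|^2\PP_z\,dt+\int\PP_z\,d\sigma .
\]
\end{lemma}

\begin{proof}
Since $\varepsilon\le1$, we may assume $\eta(z)\le\lambda_0/2$. Then
$\Im m(z)\ge\pi\lambda_0/2$. Let $h_1$ and $h_2$ be the Cauchy transforms of $v\,dt$
and $\sigma$. We have
\begin{align*}
\rho(m(t),m(z))&\le\min\Bigl(1,\frac{|m(t)-m(z)|}{\Im m(z)}\Bigr)\\
&\le C|h_1(t)-h_1(z)|+C|h_2(t)-h_2(z)|^{1/2}.
\end{align*}
As $h_1\in H^2(\Cp)$, the function $(h_1-h_1(z))^2$ has integral zero against
$\PP_z$. Therefore
\[
\int|h_1-h_1(z)|^2\PP_z\,dt=2\int(\Im h_1-\Im h_1(z))^2\PP_z\,dt\le2\pi^2\eta(z)^2 .
\]
The function $\phi=(-i(h_2-\Re h_2(z)))^{1/2}$ satisfies $|\phi|\le\sqrt2\Re\phi$.
Hence $\int|\phi|\PP_z\,dt\le(2\Im h_2(z))^{1/2}$. Finally
$|h_2-h_2(z)|^{1/2}\le|\phi|+(\Im h_2(z))^{1/2}$ and $\Im h_2(z)\le\pi\eta(z)^2$.
\end{proof}

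From now on, unless stated otherwise, we assume:
\begin{description}
\item[(H)] $d\mu=w\,dt$ on an interval $I$, where $w$ is positive and continuous,
with modulus of continuity $\omega$.
\end{description}
We let $J\Subset I$ be arbitrary. Constants depend only on $w|_I$ and on the
intervals involved. Lemma \ref{epsilon} with $v=w\mathbf 1_I$ and $\lambda=w(x)$,
after splitting the integral at $|t-x|=\sqrt y$, gives
\begin{equation}\label{epsH}
\varepsilon(z)\le C\bigl(\omega(y^{1/2})+y^{1/4}\bigr),\qquad x\in J,\ 0<y\le1 .
\end{equation}
In the same region $\Im m(z)\ge c$, and $|\Im m(z)-\pi w(x)|$ is also bounded by the
right side of \eqref{epsH}.

\subsection{Growth off the real axis}
For $n\ge1$ put
\[
\zeta_n=r_n(i),\qquad
E_n(z)=\frac{p_n(z)+a_n\zeta_np_{n-1}(z)}{\sqrt{\Im\zeta_n}},\qquad
E_n^*(z)=\overline{E_n(\bar z)} .
\]
Thus $E_n(-i)=0$. Expanding $E_n-gE_n^*$ shows that
\begin{equation}\label{QE}
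Q_n(z,\zeta)=\frac{|E_n(z)-gE_n^*(z)|^2}{1-|g|^2},\qquad
g=\frac{\zeta-\zeta_n}{\zeta-\bar\zeta_n}.
\end{equation}
The next lemma collects standard facts from the theory of de Branges spaces
\cite{dB}.

\begin{lemma}\label{debranges}
We have
\begin{equation}\label{CD}
2i(z-t)K_n(z,t)=E_n^*(z)E_n(t)-E_n(z)E_n^*(t).
\end{equation}
The polynomial $E_n(z)/(z+i)$ is a unimodular multiple of
$K_n(z,-i)/\sqrt{\kappa_n(i)}$, and so has norm one in $L^2(\mu)$. The zeros of $E_n$
lie in the open lower half-plane, and in $\Cp$
\begin{equation}\label{Ekappa}
|E_n^*|<|E_n|,\qquad4y\kappa_n(z)\le|E_n(z)|^2\le|z+i|^2\kappa_n(z).
\end{equation}
For every polynomial $R$ of degree less than $n$,
\begin{equation}\label{isometry}
\int_\R|R/E_n|^2\,dt=\pi\int|R|^2\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{CD} is the Christoffel--Darboux formula. Taking $t=\bar z$ gives
$|E_n(z)|^2-|E_n^*(z)|^2=4y\kappa_n(z)$, and in particular
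$|E_n(i)|^2=4\kappa_n(i)$. Taking $t=-i$ identifies $E_n(z)/(z+i)$. Together with the
Cauchy--Schwarz inequality this proves \eqref{Ekappa}. Real zeros are excluded by
\eqref{wronskian}. Finally, by \eqref{CD} and residues,
\[
\frac1\pi\int_\R R(t)K_n(z,t)\frac{dt}{|E_n(t)|^2}=R(z),\qquad z\in\Cp .
\]
So $dt/(\pi|E_n|^2)$ and $\mu$ have the same reproducing kernel on polynomials of
degree less than $n$, which is \eqref{isometry}.
\end{proof}

The role of the degree will be played by
\[
N=N_n=2+\log\kappa_n(i)\ge2 .
\]
Since $\|p_k\|_{L^2(I)}\le C$, we have $|p_k(i)|\le C^{k+1}$, and so $N_n\le Cn$. By
Hamburger's criterion \cite{Ak}, $N_n\to\infty$ if and only if the moment problem for
$\mu$ is determinate. This is always the case for compact support.

\begin{lemma}\label{growth}
For $x\in J$ and $0<y\le1$,
\begin{gather}
cyN-C\log(2/y)\le\log\kappa_n(z)\le CyN+C\log(2/y),\label{grow1}\\
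\sum_{k<n}|\psi_k(z)|^2\le N^C\log^2(2/y).\label{grow2}
\end{gather}
For $x\in J$ and $|y|\le1/N$,
\begin{equation}\label{grow3}
|E_n(x+iy)|+|E_n'(x+iy)|\le N^C .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{debranges}, $\int_\R|E_n|^{-2}\,dt=\pi$ and $\int_I|E_n|^2\,dt\le C$.
Jensen's inequality then gives, for any $x$ and $0<y\le1$,
\begin{equation}\label{jensen}
\int_\R\log^-|E_n|\,\PP_z\,dt+\int_I\log^+|E_n|\,\PP_z\,dt\le C\log(2/y).
\end{equation}
Also $\log|E_n(z)|=\int\log|E_n|\,\PP_z\,dt$. At $z=i$ this yields
\begin{equation}\label{mass}
\int_{\R\setminus I}\log^+|E_n|\,\PP_i\,dt=\frac N2+O(1).
\end{equation}
For $x\in J$ and $t\notin I$, the kernel $\PP_z(t)$ is comparable to $y\PP_i(t)$.
Hence $\log|E_n(z)|$ satisfies the two bounds in \eqref{grow1}, and by \eqref{Ekappa}
so does $\log\kappa_n(z)$.

Let $R$ have degree less than $n$ and norm one in $L^2(\mu)$. Then
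$|R(z)|^2\le\kappa_n(z)=\kappa_n(\bar z)$. Apply \eqref{grow1} on a slightly larger
interval, and use the sub-mean value inequality for $\log|R|$ on discs of radius
$c/N$. The mean of $\log(2/|y|)$ on such a disc is $O(\log N)$. With Cauchy's estimate
we get $|R|+|R'|\le N^C$ for $x\in J$, $|y|\le1/N$. The choice $R=E_n/(z+i)$ proves
\eqref{grow3}.

The left side of \eqref{grow2} is the supremum of $|\int R(t)(t-z)^{-1}d\mu(t)|^2$
over these $R$. Choose $J\Subset J_1\Subset I$. Use $|R|\le N^C$ on $J_1$, and the
Cauchy--Schwarz inequality outside $J_1$.
\end{proof}

\subsection{More estimates on the Weyl functions}
Under \eqref{logholder} the bound \eqref{epsH} is not integrable against $dy/y$. We
now show that $m_n$ feels the oscillation of $w$ only at scales below a negative
power of $N$. Put
\[
\Omega_n=\omega(N^{-1/4})+N^{-1/8}.
\]

\begin{lemma}\label{improved}
There is a constant $N_0$ such that, if $N\ge N_0$, $x\in J$ and $0<y\le1$,
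\[
\frac{y|m_n'(z)|}{\Im m_n(z)}\le C(\Omega_n+y),\qquad d(m_n(x+i),\zeta_n)\le C .
\]
\end{lemma}

\begin{proof}
Let $s=N^{-1/2}$. For $y\le2s$, the first estimate follows from \eqref{osc1} and
\eqref{epsH}.

Choose $J\Subset J_1\Subset I$. For $t\in J_1$, \eqref{grow1} gives
$s\kappa_n(t+is)\ge N^{-C}e^{c\sqrt N}$. So by \eqref{osc2} and \eqref{epsH},
\[
\rho(m_n(t+is),r_n(t+is))\le C\Omega_n,\qquad t\in J_1 .
\]
For the remaining real $t$ we use $\rho\le1$. If $y>2s$, apply Lemma \ref{two} to
$m_n(\cdot+is)$ and $r_n(\cdot+is)$ at the point $z-is$. The Poisson measure of
$\R\setminus J_1$ is at most $Cy$, and $y-s\ge y/2$. This proves the first estimate.

By \eqref{epsH} we can fix $z_0$ above $J$, with $\Im z_0\le1$ a positive constant,
such that $\varepsilon(z_0)\le1/8$. For large $N$, \eqref{osc2} and \eqref{grow1} give
$\rho(m_n(z_0),r_n(z_0))\le1/2$. By the Schwarz--Pick lemma,
\[
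d(m_n(x+i),r_n(i))\le d(x+i,z_0)+\log3+d(z_0,i).\qedhere
\]
\end{proof}

\begin{lemma}\label{main}
There is a constant $N_0$ such that, if $N\ge N_0$, $x\in J$ and $1/N\le y\le1$,
\[
\bigl|\log\bigl(\pi w(x)\,Q_n(x,m_n(x+iy))\bigr)\bigr|\le C(y+\Omega_n\log N).
\]
\end{lemma}

\begin{proof}
Let $z_*=x+i\delta$ with $\delta=N^{-A}$, where $A\ge1$ is a large constant, and put
$\zeta=m_n(z_*)$. By \eqref{exact} and \eqref{grow2},
\[
\frac1{Q_n(z_*,\zeta)}=\Im m(z_*)+O(1/N)=\pi w(x)+O(\Omega_n).
\]
We next replace $z_*$ by $x$ in the first argument. The Schwarz--Pick lemma and Lemma
\ref{improved} give $d(\zeta,\zeta_n)\le C+\log(1/\delta)$. So in \eqref{QE},
\[
(1-|g|^2)^{-1/2}=\cosh\frac{d(\zeta,\zeta_n)}2\le C\delta^{-1/2}.
\]
By \eqref{grow3}, if $A$ is large enough,
\[
\bigl|Q_n(z_*,\zeta)^{1/2}-Q_n(x,\zeta)^{1/2}\bigr|\le C\delta^{1/2}N^C\le C/N .
\]
Thus $|\log(\pi w(x)Q_n(x,\zeta))|\le C\Omega_n$ for large $N$. Integrating the first
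estimate of Lemma \ref{improved} along the vertical segment,
\[
d(\zeta,m_n(x+iy))\le C\int_\delta^y(\Omega_n+u)\frac{du}u\le C(y+\Omega_n\log N).
\]
Now apply \eqref{lipschitz}.
\end{proof}

\subsection{Bounds and asymptotics}
We come to the main results.

\begin{theorem}\label{bounds}
Let $\mu$ be any probability measure with finite moments that satisfies (H), and let
$J\Subset I$. There is a constant $C$, depending only on $I$, $J$ and $w|_I$, such
that for all $n\ge1$ and $x\in J$
\[
|p_{n-1}(x)|\le|E_n(x)|\le C\,N_n^{\,C\omega(N_n^{-1/4})} .
\]
In particular $\sup_J|p_n|=O(n^\epsilon)$ for every $\epsilon>0$. If
$\omega(\delta)=O(1/\log(1/\delta))$, then
\[
\sup_{n\ge0}\ \sup_{x\in J}|p_n(x)|\le C,\qquad
\sup_{n\ge1}\ \sup_{x,t\in J}|(x-t)K_n(x,t)|\le C .
\]
\end{theorem}

\begin{proof}
We have $\Im E_n(x)=a_n\sqrt{\Im\zeta_n}\,p_{n-1}(x)$, and $a_n^2\Im\zeta_n\ge1$ by
\eqref{imr}. This gives the first inequality. If $N<N_0$, the second follows from
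\eqref{grow3}. If $N\ge N_0$, then \eqref{lipschitz} and Lemmas \ref{improved} and
\ref{main} give
\[
|E_n(x)|^2=Q_n(x,\zeta_n)\le CQ_n(x,m_n(x+i))\le Ce^{C\Omega_n\log N},
\]
and $N^{-1/8}\log N$ is bounded. The other assertions follow from $N_n\le Cn$ and
\eqref{CD}.
\end{proof}

\begin{theorem}\label{asymptotics}
Let $\mu$ be determinate and satisfy (H) with $\omega(\delta)=o(1/\log(1/\delta))$.
Then for $J\Subset I$ and $0<y\le1$,
\[
\limsup_{n\to\infty}\ \sup_{x\in J}\Bigl|\log\frac{\pi w(x)\,
|p_n(x)+a_nm_n(x+iy)p_{n-1}(x)|^2}{\Im m_n(x+iy)}\Bigr|\le Cy .
\]
If moreover $a_n\to1/2$ and $b_n\to0$, then, uniformly for $x=\cos\vartheta\in J$,
\begin{gather*}
p_n(x)=\Bigl(\frac2{\pi w(x)\sin\vartheta}\Bigr)^{1/2}
\sin(n\vartheta+\gamma_n(x))+o(1),\\
p_n(x)^2-p_{n-1}(x)p_{n+1}(x)\to\frac{2\sin\vartheta}{\pi w(x)},
\end{gather*}
where the $\gamma_n$ are real and $e^{i(\gamma_{n+1}-\gamma_n)}\to1$ uniformly on $J$.
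\end{theorem}

By Rakhmanov's theorem \cite{Ra2}, the condition on $a_n$ and $b_n$ holds whenever
$\mu$ is supported in $[-1,1]$ and its density is positive a.e.\ there.

\begin{proof}
The first assertion is Lemma \ref{main}, since $\Omega_n\log N_n\to0$.

When the coefficients are bounded, $m_n$ is the Weyl function of the Jacobi matrix
with coefficients $a_{n+k},b_{n+k}$, $k\ge1$. If $a_n\to1/2$ and $b_n\to0$, these
matrices converge in norm. Hence $m_n(z)\to2(\sqrt{z^2-1}-z)$ locally uniformly in
$\Cp$, and $I\subset[-1,1]$. The limit has boundary value $-2e^{-i\vartheta}$ at $x$.
Use \eqref{lipschitz}, let $n\to\infty$ and then $y\to0$. Since the $p_n$ are bounded
on $J$, the numbers $Z_n=p_n(x)-e^{-i\vartheta}p_{n-1}(x)$ satisfy
\[
|Z_n|^2\to\frac{2\sin\vartheta}{\pi w(x)}
\]
uniformly on $J$. The recurrence gives $p_{n+1}=2xp_n-p_{n-1}+o(1)$. Therefore
$Z_{n+1}=e^{i\vartheta}Z_n+o(1)$ and $p_n^2-p_{n-1}p_{n+1}=|Z_n|^2+o(1)$. Finally
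$p_n\sin\vartheta=\Im(e^{i\vartheta}Z_n)$, and we let $n\vartheta+\gamma_n$ be an
argument of $e^{i\vartheta}Z_n$.
\end{proof}

In the next theorem (H) is not assumed, and the support need not contain an
interval.

\begin{theorem}\label{point}
Let $d\mu=w\,dt+d\mu_s$ be the Lebesgue decomposition of $\mu$. Let $x\in\R$ and
$\lambda>0$, and put
\[
h(r)^2=\frac1r\int_{x-r}^{x+r}|w(t)-\lambda|^2\,dt+\frac{\mu_s([x-r,x+r])}r .
\]
If $h(r)/r$ is integrable near $0$, then $\int_0^1\varepsilon(x+iy)\,dy/y<\infty$, and
for all $n$
\[
p_n(x)^2\le\frac1{\pi\lambda}\exp\Bigl(2\int_0^1\varepsilon(x+iy)\frac{dy}y\Bigr).
\]
\end{theorem}

\begin{proof}
Fix a small $r_1>0$ and apply Lemma \ref{epsilon} with
$v=w\mathbf 1_{[x-r_1,x+r_1]}$. A dyadic decomposition gives
\[
\eta(x+iy)\le C\sqrt y+C\sum_{j\ge0,\ 2^jy\le r_1}2^{-j/2}h(2^jy).
\]
Hence $B=2\int_0^1\varepsilon(x+iy)\,dy/y$ is finite. By \eqref{osc1}, each curve
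$y\mapsto m_n(x+iy)$, $0<y\le1$, has hyperbolic length at most $B$. In particular
$m(x+i0)$ exists in $\Cp$. Its imaginary part is $\pi\lambda$, because
$\eta(x+iy)\to0$ along a sequence.

By \eqref{strip}, $\Im(-1/m_n(x+i))\ge1$. So $\Im(-1/m_n(z))\ge e^{-B}$ on the whole
vertical segment, and \eqref{exact} gives $|\psi_n(z)|^2\le e^B\Im m(z)$. As $y\to0$,
$\Im\psi_n(z)\to\pi\lambda p_n(x)$.
\end{proof}

\subsection{Sharpness}
The following example is included for completeness; compare \cite{Am,De}.

\begin{theorem}\label{sharp}
Let $\omega_0$ be a modulus of continuity such that $\omega_0(\delta)\log(1/\delta)$
is unbounded as $\delta\to0$. There is a measure on $[-1,1]$ that satisfies (H) on
$[-\frac12,\frac12]$ with $\omega\le C\omega_0$, and for which
$\sup_n|p_n(0)|=\infty$.
\end{theorem}

\begin{proof}
We use standard facts on orthonormal polynomials $\varphi_n$ on the circle
$\xi=e^{i\tau}$, see \cite{Si1}. For real Verblunsky coefficients $\beta_n$, the
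vector $(\varphi_{n+1},\varphi_{n+1}^*)$ is obtained from $(\varphi_n,\varphi_n^*)$ by
the matrix $A(\beta_n)X$, where
\[
A(\beta)=\frac1{\sqrt{1-\beta^2}}\begin{pmatrix}1&-\beta\\-\beta&1\end{pmatrix},
\qquad X=\begin{pmatrix}\xi&0\\0&1\end{pmatrix}.
\]
These matrices lie in $U(1,1)$ and act on the unit disc by hyperbolic isometries. A
matrix in $U(1,1)$ that moves $0$ by a distance $D$ has singular values
$e^{\pm D/2}$.

\textbf{Step 1: one block.} Let $\ell$ be a large integer,
$1/\log\ell\le\epsilon\le1/2$, $r=1-\ell^{-1/2}$ and $G(\xi)=(1-r\xi)^{-\epsilon}$.
The function $v(\xi)=\frac12(G(\xi)+G(1/\xi))$ has real part at least $1/2$ for
$r<|\xi|<1/r$. So the Fourier coefficients of $1/v$ are at most $2r^{|k|}$ in modulus,
and the partial sum $R$ of order $\ell$ satisfies $1/R-v=O(e^{-\sqrt\ell/2})$ in the
$C^1$ norm. The probability measure proportional to $d\tau/R$ has real Verblunsky
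coefficients $\beta_0,\dots,\beta_{\ell-1},0,0,\dots$. Its Carath\'eodory function is
$F=G+O(1/\ell)$ on the circle, whence
\[
|\arg F|\le2\epsilon,\qquad F(1)\ge\tfrac12\ell^{\epsilon/2}.
\]

Let $\mathcal T=A(\beta_{\ell-1})X\cdots A(\beta_0)X$. The block of coefficients
\[
-\beta_{\ell-1},\dots,-\beta_0,\ 0,\ \beta_0,\dots,\beta_{\ell-1}
\]
has matrix $\mathcal B=\mathcal T\,\overline{\mathcal T}^{\,-1}X$. By Schur's algorithm
and Geronimus' theorem, $\overline{\mathcal T}^{\,-1}$ sends $0$ to $(F-1)/(F+1)$, and
so $\mathcal T^{-1}$ sends $0$ to the conjugate point. Thus $\mathcal B$ moves $0$ by
the distance between $F$ and $\bar F$ in the right half-plane, which is
$O(\epsilon)$. Since $|\varphi_n|=|\varphi_n^*|$, the whole block multiplies
$|\varphi_n|$ by $e^{O(\epsilon)}$, uniformly on the circle. At $\xi=1$, however, its
first $\ell$ or $\ell+1$ steps multiply $\varphi_n(1)$ by
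\[
\prod_{k<\ell}\Bigl(\frac{1+\beta_k}{1-\beta_k}\Bigr)^{1/2}=F(1)^{1/2}
\ge\tfrac12\ell^{\epsilon/4}.
\]

\textbf{Step 2: concatenation.} Join blocks with parameters $\ell_j$ and
$\epsilon_j=2^{-j}\omega_0(1/\ell_j)$, $j\ge1$, and let the $j$th block end at $n_j$.
We can choose $\ell_j\ge n_{j-1}$ so that $\epsilon_j\le2^{-j}$ and
$\epsilon_j\log\ell_j\ge j$. Then $|\varphi_{n_j}|^2$ converges uniformly to a positive
even function $1/W$, and the orthogonality measure is $W\,d\tau/2\pi$. The difference
$|\varphi_{n_j}|^2-|\varphi_{n_{j-1}}|^2$ is a trigonometric polynomial of degree at
most $4\ell_j$ and size $O(\epsilon_j)$. By Bernstein's inequality, the modulus of
continuity of $W$ is at most
\[
C\sum_j2^{-j}\omega_0(1/\ell_j)\min(1,\ell_j\delta)\le C\omega_0(\delta).
\]
In the middle of each block, $\varphi_n(1)\ge ce^{j/4}$ for two consecutive $n$. So
$\varphi_{2k}(1)$ is unbounded.

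Let $\mu$ be the image of $W\,d\tau/2\pi$ under $x=\sin(\tau/2)$, $|\tau|\le\pi$. It is
even, so $p_{2k}$ is, up to sign, the $k$th orthonormal polynomial in
$1-2x^2=\cos\tau$. Szeg\H{o}'s formula \cite[Theorem 11.5]{Sz} gives
\[
|p_{2k}(0)|=\frac{2\varphi_{2k}(1)}{\sqrt{2(1-\beta_{2k-1})}}\ge\varphi_{2k}(1),
\]
where $\beta_n$ now denotes the concatenated sequence.
\end{proof}

\section{Measures with a locally H\"older weight}\label{holder}

In this section $\mu$ is determinate and satisfies (H) with $w\in C^\alpha(I)$,
$0<\alpha<1$. Fix $J\Subset I_0\Subset I_1\Subset I$, and define on $\Cp$
\[
g_n=\frac{m_n-\zeta_n}{m_n-\bar\zeta_n},\qquad F_n=E_n-g_nE_n^* .
\]
The phase $\Theta_n$ is any primitive on $I_0$ of the real analytic function
\begin{equation}\label{phase}
\Theta_n'(x)=\frac1\pi\int_{\R\setminus I_1}\frac{\log|F_n(t)|}{(t-x)^2}\,dt .
\end{equation}

We shall use two classical facts. By the Plemelj--Privalov theorem, the Cauchy
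integral of a $C^\alpha$ function on an interval is $C^\alpha$ up to any smaller
interval, with control of the norm. Also, if $F$ is holomorphic and zero-free in $\Cp$
with bounded argument, then $(\log F)/(z+i)\in H^2(\Cp)$, and
\begin{equation}\label{schwarz}
\log|F(z)|=\int\log|F|\,\PP_z\,dt,\qquad
\frac{F'(z)}{F(z)}=\frac1{\pi i}\int\frac{\log|F(t)|}{(t-z)^2}\,dt .
\end{equation}

\begin{lemma}\label{fits}
The objects $E_n$, $N_n$ and $\Theta_n$ satisfy (P1)--(P3).
\end{lemma}

\begin{proof}
(P1) follows from Lemma \ref{debranges} and Theorem \ref{bounds}. For the weak
convergence, note that the coefficient of $p_k$ in the polynomial $E_n(t)/(t+i)$ has
modulus at most $|p_k(i)|/\sqrt{\kappa_n(i)}$, which tends to zero.

The function $F_n/E_n=1-g_nE_n^*/E_n$ has positive real part, is bounded by $2$, and
equals $1$ at $i$. Hence \eqref{schwarz} applies to it and to $F_n$, and
\begin{equation}\label{FE}
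\int\bigl|\log|F_n|-\log|E_n|\bigr|\,\PP_i\,dt\le2\log2 .
\end{equation}
Together with \eqref{jensen} and \eqref{mass}, this shows that
\[
\int_{\R\setminus I_1}\log^+|F_n|\,\PP_i\,dt=\frac{N_n}2+O(1),\qquad
\int_\R\log^-|F_n|\,\PP_i\,dt\le C .
\]
For $x\in I_0$ and $t\notin I_1$, $(t-x)^{-2}$ is comparable to $\PP_i(t)$, and
$|t-x|^{-3}\le C\PP_i(t)$. So (P2) holds for large $n$.

We turn to (P3). Let $x\in I_1$ and $0<y\le1$. By the Plemelj--Privalov theorem,
$\rho(m(t),m(z))\le C\min(1,|t-z|^\alpha)$, and so $\varepsilon(z)\le Cy^\alpha$. By
\eqref{osc1},
\[
\frac{2|g_n'(z)|}{1-|g_n(z)|^2}=\frac{|m_n'(z)|}{\Im m_n(z)}\le Cy^{\alpha-1}.
\]
With the second estimate of Lemma \ref{improved}, this gives $|g_n|\le1-c$ in this
region for large $n$. Integrating $g_n'$ along vertical and horizontal segments, we
see that $g_n$ extends continuously to $I_1$ and is bounded in $C^\alpha(I_1)$
uniformly in $n$. Letting $y\to0$ in \eqref{exact} and \eqref{QE}, we obtain an
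analogue of Khrushchev's formula \cite{Kh}:
\[
|F_n|^2=\frac{1-|g_n|^2}{\pi w}\qquad\text{on }I_1 .
\]
Thus $\log|F_n|$ is also bounded in $C^\alpha(I_1)$.

Write $F_n=|F_n|e^{-i\theta_n}$ on $I_1$, with $\theta_n$ continuous. By
\eqref{schwarz} and \eqref{phase}, for $x\in I_0$,
\[
\theta_n(x)-\Theta_n(x)=\text{const}+\frac1\pi\Re\int_{I_1}
\frac{\log|F_n(t)|}{t-x-i0}\,dt .
\]
So the $C^\alpha(I_0)$ seminorms of $\theta_n-\Theta_n$ are bounded. Solving
$F_n=E_n-g_n\overline{E_n}$ for $E_n$, we find
\[
\sqrt{\pi w}\,E_n=\frac{e^{-i\theta_n}+g_ne^{i\theta_n}}{\sqrt{1-|g_n|^2}}
\qquad\text{on }I_1 .
\]
For real $\theta,\theta'$ and $|g|<1$,
\[
\Im\bigl((e^{i\theta}+\bar ge^{-i\theta})(e^{-i\theta'}+ge^{i\theta'})\bigr)
=(1-|g|^2)\sin(\theta-\theta').
\]
Insert the formula for $E_n$ in (P1), and replace $g_n(t)$ by $g_n(x)$ and then
$\theta_n$ by $\Theta_n$. This gives
\[
\pi\sqrt{w(x)w(t)}\,(x-t)K_n(x,t)=\sin(\Theta_n(x)-\Theta_n(t))+O(|x-t|^\alpha).
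\]
Since $\sqrt{w(t)/w(x)}=1+O(|x-t|^\alpha)$, (P3) follows.
\end{proof}

\subsection{Convergence of partial sums}

\begin{theorem}\label{equi}
Let $\mu$ be determinate and satisfy (H) with $w\in C^\alpha(I)$. Let
$2\le q<\infty$, $q>1/\alpha$, and $f\in L^2(\mu)\cap L^q(I_0)$. Then, uniformly for
$x\in J$,
\[
\lim_{n\to\infty}\Bigl(S_nf(x)-\frac1\pi\int_{I_0}
\frac{\sin(\Theta_n(x)-\Theta_n(t))}{x-t}f(t)\,dt\Bigr)=0 .
\]
If $\alpha>1/2$, this holds for every $f\in L^2(\mu)$.
\end{theorem}

\begin{proof}
Combine Theorem \ref{criterion} and Lemma \ref{fits}.
\end{proof}

The classical tests now hold for $f\in L^2(\mu)$ in their usual form.
\begin{itemize}
\item (Riemann) If $f$ vanishes on $I_0$, then $S_nf\to0$ uniformly on $J$.
\item (Dini) If $f$ is Dini continuous on $I_0$, then $S_nf\to f$ uniformly on $J$.
\item (Jordan) If $f$ has bounded variation on $I_0$, then
$S_nf(x)\to\frac12(f(x+)+f(x-))$ at every $x\in J$.
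\end{itemize}
The third follows from Theorem \ref{equi} and Lemma \ref{jordan}. The first two are
Lemma \ref{dini}. They use only (P1), so they remain true when $w$ merely satisfies
\eqref{logholder}.

We end by deciding when the phase can be taken to be $-n\arccos x$. Let $S_n^0$ be
the partial sums for the Chebyshev measure $dx/(\pi\sqrt{1-x^2})$. Thus $S_n^0f$ is a
partial sum of the cosine series of $f(\cos\vartheta)$.

\begin{theorem}\label{cosine}
Let $\mu$ be supported in $[-1,1]$ and satisfy (H) on $I\subset(-1,1)$ with
$w\in C^\alpha(I)$, $1/2<\alpha<1$. The following are equivalent.
\begin{enumerate}
\item[(a)] For every $f\in L^2(\mu)$, $S_nf-S_n^0(f\mathbf 1_I)\to0$ uniformly on
every $J\Subset I$.
\item[(b)] There is a point $x$ in the interior of $I$ such that $S_nf(x)-S_n^0f(x)$
is bounded for every $f\in L^2(I)$, extended by zero.
\item[(c)] The Szeg\H{o} condition \eqref{szego} holds.
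\end{enumerate}
\end{theorem}

Implications of the type (c)$\Rightarrow$(a) belong to the classical theory
\cite{Sz,Ge,Fr}. The point here is the converse.

\begin{proof}
Let $\Phi(z)=z+\sqrt{z^2-1}$, with $|\Phi|>1$ off $[-1,1]$, and let
$T_n=\frac12(\Phi^n+\Phi^{-n})$ be the Chebyshev polynomials. Put
$h_n=\log|E_n/\Phi^n|$ and $\Theta_n^0(x)=-n\arccos x$. On $\R$ we have
$|\Phi|^{2n}\le C(1+t^2)(1+T_{n-1}^2)$. So \eqref{isometry} gives
$\int e^{-2h_n}\PP_i\,dt\le C$. As $h_n\le C$ on $I_1$, it follows that
\[
\int h_n^-\PP_i\,dt\le C,\qquad
\Lambda_n:=\int_{\R\setminus I_1}h_n^+\PP_i\,dt=h_n(i)+O(1).
\]
By \eqref{schwarz}, $(\Theta_n^0)'$ is given by \eqref{phase} with $\Phi^n$ in place of
$F_n$. Using \eqref{FE}, we get
\begin{equation}\label{gap}
c\Lambda_n-C\le(\Theta_n-\Theta_n^0)'\le C\Lambda_n+C\qquad\text{on }I_0 .
\end{equation}

We claim that $\Lambda_n$ is bounded if and only if (c) holds. Since
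$|E_n(i)|^2=4\kappa_n(i)$, it is bounded exactly when $p_n(i)/\Phi(i)^n$ is. By
orthogonality,
\[
p_n(z)\psi_n(z)=\int\frac{p_n^2\,d\mu}{t-z},\qquad
T_n(z)\psi_n(z)=\int\frac{T_np_n\,d\mu}{t-z}.
\]
The first identity shows that $\frac12\le|p_n(i)\psi_n(i)|\le1$ and that $\psi_n$ has
no finite zeros off $[-1,1]$. The second shows that the functions $\psi_n\Phi^{n+1}$
are uniformly bounded on compact subsets of $\overline{\mathbb C}\setminus[-1,1]$.
Their value at infinity is $-2^{n+1}a_1\cdots a_n$. By Harnack's inequality,
$p_n(i)/\Phi(i)^n$ is bounded if and only if $\inf_n2^na_1\cdots a_n>0$. For measures
on $[-1,1]$ this is equivalent to \eqref{szego}, by the Szeg\H{o}--Shohat theorem
\cite[Chapter 1]{Si2}. The claim is proved.

If (c) holds, \eqref{gap} shows that (P2) and (P3) remain valid with $\Theta_n^0$ and
$n$ in place of $\Theta_n$ and $N_n$. The same applies to the Chebyshev measure. By
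Theorem \ref{criterion}, the two expansions are equiconvergent with the same integral,
which gives (a). Clearly (a) implies (b).

Assume (b), and choose $J$ containing $x$. Put $A(t)=\Theta_n(t)-\Theta_n(x)$ and
$B(t)=\Theta_n^0(t)-\Theta_n^0(x)$. Since $\alpha>1/2$, the uniform boundedness
principle and (P3) for the two measures give
\begin{equation}\label{square}
\int_{I_0}\cos^2\frac{A+B}2\,\sin^2\frac{A-B}2\,\frac{dt}{(t-x)^2}\le C .
\end{equation}
Suppose that $\Lambda_n\to\infty$ along a subsequence. By \eqref{gap} there is $c_1>0$
such that, for large $n$ in this subsequence,
\[
\Bigl|\sin\frac{A-B}2\Bigr|\ge c\Lambda_n|t-x|\qquad\text{for }|t-x|\le c_1/\Lambda_n .
\]
The function $A+B$ vanishes at $x$, and its derivative is positive with comparable
maximum and minimum. Also $\int_0^L\cos^2u\,du\ge cL$ for all $L>0$. So the mean of
$\cos^2\frac{A+B}2$ over $|t-x|\le c_1/\Lambda_n$ is bounded below. The integral in
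\eqref{square} is then at least $c\Lambda_n$, a contradiction. Thus $\Lambda_n$ is
bounded, and (c) holds.
\end{proof}

\end{document}
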